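\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bB}{\mathbf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Maximum Principle for Fully Nonlinear Stochastic PDEs with Obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
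A maximum principle is established for fully nonlinear, possibly degenerate, stochastic PDEs with obstacle. The equation is driven by several Brownian motions, or by any geometric rough path, and the noise coefficients are arbitrary smooth functions of the position, the solution and its gradient. Under a growth condition we deduce global well-posedness, with or without obstacle. The same method constructs motion by mean curvature with a spatially inhomogeneous noise.
\end{abstract}

\section{Introduction}

The subject of this paper is the following obstacle problem on the torus $\T^d$:
\begin{equation}\label{eq}
\left\{\begin{aligned}
&du=F(t,x,u,Du,D^2u)\,dt+\sum_{k=1}^m H_k(x,u,Du)\circ dB^k_t+\nu,\\
&u\ge S,\qquad u(0)=u_0 .
\end{aligned}\right.
\end{equation}
The operator $F$ is degenerate elliptic, and $\nu$ stands for the minimal push that keeps $u$ above $S$.

For a uniformly elliptic drift in divergence form, Denis, Matoussi and Zhang solved the obstacle problem in Sobolev spaces \cite{DMZ1} and proved a maximum principle for its local solutions \cite{DMZ2}. Their noise is a nonlinear function of $(x,u,Du)$, but it has to be dominated by the diffusion, with a margin. For noise that is linear in the gradient, boundedness and regularity are studied in \cite{DG,ASV}. In \eqref{eq} the Stratonovich correction supplies exactly the diffusion that stochastic parabolicity demands, and we ask for no more.

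Without obstacle, \eqref{eq} is the equation put forward by Lions and Souganidis in 1998 \cite{LS1}. Its well-posedness is known when the noise has a special structure:
\begin{itemize}
\item $H_k=H_k(p)$ does not depend on $x$ or $u$ \cite{LS1,LS3};
\item $H_k$ is independent of the gradient or affine in it, so that a change of variables removes the noise \cite{LS2,BM,CFO,BKMZ};
\item there is a single path, and $H(x,p)$ is a Riemannian or a convex Hamiltonian \cite{FGLS,See1}.
\end{itemize}
The closest earlier work is in the lecture notes \cite{Sou}. They treat further Hamiltonians $H(x,p)$ with one path, and outline an argument of Lions and Souganidis for first order equations with coefficients $H_k(x,p)$ and several Brownian paths. Seeger \cite{See2} obtains existence for coefficients $H_k(x,p)$, assuming the comparison principle. For general $H_k(x,u,p)$, Buckdahn, Keller, Ma and Zhang \cite{BKMZ} develop a local theory of classical solutions and prove a partial comparison principle. We know of no well-posedness theorem for the general equation. Our main results can be summarized as follows.

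\begin{theorem}\label{intro}
Let $B$ be a Brownian motion, or a geometric rough path of any H\"older exponent. Let the $H_k$ be smooth, let $F$ be an Isaacs operator with locally Lipschitz coefficients, and let $S$ be continuous and Lipschitz in $x$.
\begin{enumerate}
\item If $u$ is a bounded subsolution in an open set $\cO\subset\T^d$ and $v$ is a bounded supersolution which is Lipschitz in $x$, then
\[
\sup_{[0,T]\times\overline\cO}(u-v)^+\le C\sup_{(\{0\}\times\overline\cO)\cup([0,T]\times\partial\cO)}(u-v)^+ .
\]
\item Under the growth condition {\bf(HG)} below, for every Lipschitz $u_0\ge S(0)$ the problem \eqref{eq} has exactly one continuous solution on $[0,T]$. This solution is Lipschitz in $x$ and is a locally Lipschitz function of the rough path.
\end{enumerate}
\end{theorem}

No convexity, commutation or nondegeneracy is assumed. An example is the motion of a graph with normal velocity equal to its mean curvature plus $\sum_k\beta_k(x)\circ\dot B^k$. Variational methods have treated such flows for curves \cite{EvR} and, in higher dimension, for noise that is constant in space \cite{DHR}. We also construct this motion for arbitrary fronts, beyond singularities.

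From Lions and Souganidis we take the use of smooth solutions of the noise part as test functions, and the doubling of variables in that part. The known difficulty is that the doubled test function, started from $|x-y|^2/2\eps$, may stay smooth only for a time which vanishes with $\eps$. We regard this function as the generating function of a contact transformation at distance $O(\eps)$ from the identity. The noise acts on that transformation by conjugation, which preserves the order of the distance. The lifetime is therefore independent of $\eps$, provided that the gradients stay bounded and the difference of the two solutions is itself $O(\eps)$. We secure this by taking $\eps$ proportional to the quantity to be estimated. The same test function, restricted to an annulus, gives a global gradient bound.

Our theorems do not contain those of \cite{DMZ2}, where the coefficients are only measurable in $x$. The obstacle condition is understood here in the viscosity sense, and when the noise depends on $u$ we need Lipschitz data.

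Section 2 fixes the setting. The maximum principle is proved in Section 3. Section 4 contains the a priori estimates and the existence theorem, and Section 5 treats moving fronts. One technical proof is postponed to the Appendix.

\section{Preliminaries}

\subsection{Characteristics}

Functions on $\T^d$ are identified with periodic functions. We write $z=(x,r,p)$ or $z'=(y,s,q)$ for points of $J=\R^d\times\R\times\R^d$, and call a subset of $J$ bounded if its last two coordinates are bounded. The jet of a function $\phi$ is $j\phi(x)=(x,\phi(x),D\phi(x))$. For a symmetric matrix $A$ we put $A[e]=Ae\cdot e$. Lipschitz constants, denoted $\Lip$, always refer to the space variable.

Let $\theta=dr-p\cdot dx$. A local diffeomorphism $\Phi$ of $J$ is a \emph{contact map} if $\Phi^*\theta=\lambda\theta$ with $\lambda>0$. To a smooth function $h$ on $J$ one associates the vector field
\[
X_h=(-h_p,\ h-p\cdot h_p,\ h_x+p\,h_r),
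\]
which satisfies $\theta(X_h)=h$ and $\mathcal L_{X_h}\theta=h_r\theta$. Conversely, if $\mathcal L_Z\theta$ is a multiple of $\theta$, Cartan's formula gives $Z=X_{\theta(Z)}$.

We fix $T>0$ and $\alpha\in(0,1/2]$. By a \emph{rough path} $\bB$ we mean a limit of lifts of smooth $\R^m$-valued paths on $[0,T]$ in the inhomogeneous $\alpha$-H\"older rough path metric $\varrho$. All constants may depend on $\alpha$, $T$, the coefficients, and a bound for the norms of the rough paths involved. They do not depend on the paths in any other way.

We use the following form of Lyons' continuity theorem \cite[Chapters 10 and 11]{FV}. Vector fields which are bounded with all their derivatives generate, along $\bB$, a flow of diffeomorphisms $\Phi_{t',t}$, with $\Phi_{t,t'}=\Phi_{t',t}^{-1}$. If $\Phi'$ is the flow along $\bB'$, then for each $n$
\begin{equation}\label{flow}
\|\Phi_{t',t}-\Id\|_{C^n}\le C_n|t-t'|^\alpha,\qquad
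\|\Phi_{t',t}-\Phi'_{t',t}\|_{C^n}\le C_n\,\varrho(\bB,\bB').
\end{equation}
The constants depend on the fields only through bounds on their derivatives.

We apply this, after a cut-off, to the system
\[
dz=\sum_kX_{H_k}(z)\,d\bB^k,\qquad d\log\lambda=\sum_k\partial_rH_k(z)\,d\bB^k .
\]
On each bounded subset of $J$, and for $|t-t'|$ small, we obtain maps $\Phi_{t',t}$ satisfying \eqref{flow} and factors with $\|\lambda_{t',t}-1\|_{C^n}\le C_n|t-t'|^\alpha$. The identity $\Phi_{t',t}^*\theta=\lambda_{t',t}\theta$ holds for smooth paths, hence in general.

Let $\phi$ be smooth. For $t$ close to $t'$, the map $\Phi_{t',t}$ sends the image of $j\phi$ locally to a graph over $x$ on which $\theta$ vanishes. This graph is the jet of a smooth function, denoted $\sP_{t',t}\phi$. It is the local solution of $dw=\sum_kH_k(jw)\,d\bB^k$ with $w(t')=\phi$. If $\Phi_{t',t}(j\phi(x'))=j\sP_{t',t}\phi(x)$, we call $x'$ the \emph{foot} of $x$. When $\phi$ depends smoothly on a parameter $a$,
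\begin{equation}\label{var}
\partial_a\big(\sP_{t',t}\phi\big)(x)=\lambda_{t',t}(j\phi(x'))\,\partial_a\phi(x').
\end{equation}
Indeed, the value of $\theta$ on the velocity of any curve $a\mapsto j\phi_a(x'(a))$ is $\partial_a\phi_a(x')$, and the same is true of the image curve. In particular $\sP_{t',t}$ preserves the order of nearby functions.

\subsection{Hypotheses}

\textbf{Assumption (H):} The functions $H_1,\dots,H_m$ are smooth on $J$, and
\[
F(t,z,X)=\inf_{i}\sup_{j}\big\{\tr\big(\sigma^{ij}(t,z)\sigma^{ij}(t,z)^{\top}X\big)+f^{ij}(t,z)\big\}
\]
for arbitrary index sets and matrices $\sigma^{ij}$ of a fixed size. On each bounded set, $\sigma^{ij}$ and $f^{ij}$ are bounded, continuous in $t$ and Lipschitz in $z$, uniformly in all the other variables and in the indices. All coefficients are periodic in $x$.

\medskip\noindent
\textbf{Assumption (O):} The obstacle $S$ is continuous on $[0,T]\times\T^d$, and $\Lip S:=\sup_t\Lip S(t)<\infty$.

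\medskip
Global existence needs a growth condition, since $H=rp$ produces shocks. We say that $h$ is a \emph{symbol of order zero} if
$|\partial_{x,r}^{\beta}\partial_p^{\gamma}h|\le C_{\beta\gamma}(1+|p|)^{-|\gamma|}$
for all multi-indices. Let $n(p)=(-p,1)/\sqrt{1+|p|^2}$.

\medskip\noindent
\textbf{Assumption (HG):} Assumption {\bf(H)} holds, and:
\begin{enumerate}
\item $\partial_pH_k$, $H_k-p\cdot\partial_pH_k$ and $\partial_rH_k$ are symbols of order zero;
\item $\sigma^{ij}=\bar\sigma^{ij}(t,x,n(p))$ and $f^{ij}=b^{ij}(t,x,n(p))\cdot p+\bar f^{ij}(t,x,r,n(p))$, where $\bar\sigma^{ij},b^{ij},\bar f^{ij}$ are uniformly bounded and uniformly Lipschitz in $(x,r,n)$.
\end{enumerate}

\begin{example}
Assumption {\bf(HG)} allows
\[
H_k=\beta_k(x)\sqrt{1+|p|^2}+\gamma_k(x)\cdot p+h_k(x,r,p),
\]
with $\beta_k,\gamma_k$ smooth and $h_k$ any symbol of order zero. The operator $F$ may be zero, the Laplacian, a Bellman or Isaacs operator with bounded Lipschitz coefficients, or the mean curvature operator for graphs, for which $\sigma=(I+p\otimes p)^{-1/2}$.
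\end{example}

\begin{remark}\label{scale}
Assume {\bf(HG)}, let $R\ge1$ and put $\hat p=p/R$. In the variables $(x,r,\hat p)$, the field $X_H$ reads
$(-H_p,\ H-p\cdot H_p,\ H_x/R+\hat pH_r)$.
On $\{1/8\le|\hat p|\le8\}$ this field and $H_r$ are bounded with all their derivatives, uniformly in $R$ and $r$. So the short time estimates for $\Phi-\Id$ and $\lambda-1$ hold in these variables on $\{1/5\le|\hat p|\le5\}$, uniformly in $R$ and $r$. In the original variables they hold on $\{|p|\le1\}$, uniformly in $r$.
\end{remark}

\subsection{Pathwise solutions}

\begin{definition}\label{def}
Let $\cO\subset\T^d$ be open. An upper semicontinuous function $u$ on $[0,T]\times\overline\cO$ is a \emph{subsolution} in $\cO$ if the following holds. Let $(t_0,x_0)\in(0,T]\times\cO$ satisfy $u(t_0,x_0)>S(t_0,x_0)$, and let $\phi(t,x)$ be smooth. Suppose that
\[
u(t,x)\le\big(\sP_{t_0,t}\phi(t,\cdot)\big)(x)\quad\text{for $(t,x)$ near $(t_0,x_0)$, $t\le t_0$,}
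\]
with equality at $(t_0,x_0)$. Then $\partial_t\phi\le F(t_0,j\phi,D^2\phi)$ at $(t_0,x_0)$.

A lower semicontinuous function $v\ge S$ is a \emph{supersolution} if the same implication, with both inequalities reversed, holds at every point of $(0,T]\times\cO$. A \emph{solution} is a continuous function which is both. When $\cO$ is not mentioned, it is $\T^d$.
\end{definition}

If the $H_k$ do not depend on $r$ and $\phi=\phi_1(x)+\phi_2(t)$, these are the test functions of \cite{LS1,LS3}.

The base time can be changed. Suppose that $w(t)=\sP_{t',t}\phi(t)$ touches a subsolution from above at $(t_0,x_0)$, as in the definition. Writing $w(t)=\sP_{t_0,t}\big(\sP_{t',t_0}\phi(t)\big)$ and using \eqref{var}, we get
\begin{equation}\label{base}
\lambda_{t',t_0}\,\partial_t\phi(t_0,x')\le F\big(t_0,jw(t_0,x_0),D^2w(t_0,x_0)\big),
\end{equation}
where $x'$ is the foot of $x_0$. The reverse inequality holds for supersolutions.

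\begin{lemma}\label{stab}
Assume {\bf(H)}.
\begin{enumerate}
\item If $B$ is smooth, every continuous viscosity solution of
\begin{equation}\label{classical}
\min\Big\{\partial_tu-F-\sum_kH_k\dot B^k,\ u-S\Big\}=0
\end{equation}
is a solution in the sense of Definition \ref{def}.
\item Let $u^n$ be solutions for rough paths $\bB^n$ and continuous obstacles $S^n$. If $\varrho(\bB^n,\bB)\to0$, and $S^n\to S$ and $u^n\to u$ uniformly, then $u$ is a solution for $(\bB,S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth $B$ the test function is smooth, and its time derivative at $t_0$ is $\partial_t\phi+\sum_kH_k(j\phi)\dot B^k$. An extremum which is one-sided in time is reduced to an interior one by the usual penalty $\gamma/(t_0-t)$. This proves the first claim.

For the second, let $\phi$ be as in Definition \ref{def}. By \eqref{var}, adding $\gamma(t_0-t+|x-x_0|^2)$ to $\phi$ makes the inequality strict away from $(t_0,x_0)$. Let $a_n$ be the least number such that $u^n\le\sP^n_{t_0,t}(\phi(t)+a_n)$ on a fixed small closed backward neighbourhood. Then $a_n\to0$, and equality holds at points tending to $(t_0,x_0)$. For large $n$ we have $u^n>S^n$ at these points. Apply \eqref{base}, let $n\to\infty$, and then let $\gamma\to0$. Supersolutions are treated in the same way.
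\end{proof}

\section{Maximum principle for local solutions}

\subsection{The doubled test function}

Let $\bB,\bB'$ be two rough paths, with flows $\Phi,\Phi'$, and let $I=[t_1,t_2]\subset[0,T]$. We say that a function $\Psi(x,y,s)$ with $\Psi_s>0$ \emph{generates} a map $\cT$ if
\[
\cT\big(y,s,-\Psi_y/\Psi_s\big)=(x,\Psi,\Psi_x).
\]
Given $\eps>0$, $R\ge1$ and $\kappa\in[0,1]$, we put
\[
\psi^0(c,s,\xi)=c+\tfrac12|\xi|^2-\kappa s^2 .
\]
Where $2\eps R\kappa s<1$, the function $s+\eps R\psi^0(c,s,(x-y)/\eps)$ generates the contact map
\[
\cT^c(y,s,q)=\big(y+\eps\xi,\ s+\eps R\psi^0(c,s,\xi),\ R\xi\big),\qquad \xi=(1-2\eps R\kappa s)\,q/R .
\]
For $t\in I$ we define
\[
\cT^c_t=\Phi_{t_1,t}\circ\cT^c\circ\Phi'_{t,t_1},
\]
and we look for a generating function of the form
\begin{equation}\label{Psi}
\Psi^c_t(x,y,s)=s+\eps R\,\psi_t(c,y,s,\xi),\qquad \xi=\frac{x-y}{\eps}.
\end{equation}
Writing $r=\Psi$, $p=\Psi_x$, $\mu=\Psi_s$ and $q=-\Psi_y/\mu$, we then have
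\begin{equation}\label{rel}
r-s=\eps R\psi,\qquad \mu=1+\eps R\psi_s,\qquad p=\mu q+\eps R\psi_y .
\end{equation}

The point of the next lemma is that $\tau$ depends neither on $\eps$ nor on $R$.

\begin{lemma}\label{test}
Let $\ell\ge1$ and $\eta>0$. There exist $\tau,\delta>0$ such that, if $|I|\le\tau$, the map $\cT^c_t$ has a generating function \eqref{Psi} with
\[
\|\psi_t-\psi^0\|_{C^2}\le\eta,\qquad |q/R-\xi|\le\eta ,
\]
in each of the following situations.
\begin{enumerate}
\item[(a)] {\bf(H)} holds, $R=1$, $\kappa=0$ and $\varrho(\bB,\bB')/\delta\le\eps\le\ell$. The domain is a neighbourhood of $\{|c|,|s|,|\xi|\le\ell\}$.
\item[(b)] {\bf(HG)} holds, $\bB=\bB'$, $R\ge1$ is arbitrary and $\eps\le\eps_0(R)$. The domain is a neighbourhood of $\{|c|,|s|\le\ell,\ \frac12\le|\xi|\le\frac32\}$.
\end{enumerate}
The function $\psi_t$ is smooth and periodic in $y$, and its derivatives are continuous in $t$.
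\end{lemma}

\begin{proof}
Put $\hat q=q/R$, and write the first two components of $\cT^c_t(y,s,q)$ as $y+\eps\Xi$ and $s+\eps R\Sigma$. It is enough to show that
\begin{equation}\label{close}
(\Xi,\Sigma)\ \text{ is as close as we wish to }\ \big(\hat q,\psi^0(c,s,\hat q)\big)\ \text{ in } C^2
\end{equation}
as a function of $(c,y,s,\hat q)$, on a slightly larger domain. Indeed, $\hat q\mapsto\Xi$ can then be inverted, and we let $\psi_t$ be $\Sigma$ expressed in the variables $(c,y,s,\Xi)$. The estimates follow from the inverse function theorem. Since $\cT^c_t$ is a contact map, its last component $p$ satisfies
\[
d\Psi-p\cdot dx=\mu\,(ds-q\cdot dy)
\]
for some $\mu>0$. This says that $\Psi$ generates $\cT^c_t$.

\emph{Case (a).} Here $\cT^c=\Id+\eps Z$ with $Z=(q,\,c+|q|^2/2,\,0)$. Omitting the time indices,
\[
\frac{\cT^c_t-\Id}{\eps}
=\Big(\int_0^1D\Phi(\Id+a\eps Z)\,Z\,da+\frac{\Phi-\Phi'}{\eps}\Big)\circ(\Phi')^{-1}.
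\]
By \eqref{flow}, the right side differs from $Z$ by at most $C(\tau^\alpha+\delta)$ in $C^2$ on bounded sets. This proves \eqref{close}.

\emph{Case (b).} The map $\cT^c$ is smooth in $\eps$ and is the identity at $\eps=0$. Its derivative $Z$ at $\eps=0$ is such that $\mathcal L_Z\theta$ is a multiple of $\theta$, and
\[
\theta(Z)=-RK,\qquad K=\tfrac12|\hat q|^2-c+\kappa s^2 .
\]
For fixed $R$, as $\eps\to0$, the quotient $(\cT^c_t-\Id)/\eps$ converges in $C^2$, uniformly in $t$, to the image of $Z$ under $\Phi_{t_1,t}$. This image is $X_{-RK_t}$, where $K_t=(\lambda_{t_1,t}K)\circ\Phi_{t,t_1}$. Hence
\[
\Xi\longrightarrow\partial_{\hat q}K_t,\qquad \Sigma\longrightarrow\hat q\cdot\partial_{\hat q}K_t-K_t .
\]
By Remark \ref{scale}, $\|K_t-K\|_{C^3}\le C\tau^\alpha$ for $\frac14\le|\hat q|\le2$ and $|c|,|s|\le\ell+1$, with $C$ independent of $R$. Choosing first $\tau$ and then $\eps_0(R)$, we obtain \eqref{close}.
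\end{proof}

The following lemma plays the part that It\^o's formula has in the variational theory. The noise does not appear in its conclusion. It is proved in the Appendix.

\begin{lemma}\label{touch}
Let $\Psi$ be given by Lemma \ref{test}, and let $c(t)=c_*+C_1(t-t_1)$. Let $u$ be a subsolution for $(\bB,S)$, and let $v$ be a supersolution for $\bB'$ and some obstacle, with $|v|\le\ell$. Suppose that
\begin{equation}\label{ineq}
u(t,x)\le\Psi^{c(t)}_t\big(x,y,v(t,y)\big)
\end{equation}
for $(t,x,y)$ near $(t_0,x_0,y_0)$ and $t\le t_0$, with equality at that point. Suppose also that $t_0>t_1$, that $x_0$ and $y_0$ are interior to the domains of $u$ and $v$, and that $u(t_0,x_0)>S(t_0,x_0)$.

Put $s=v(t_0,y_0)$, $z=(x_0,r,p)$ and $z'=(y_0,s,q)$, with $r,p,q,\mu$ as in \eqref{rel}. Let $e_l$ and $e'_l$ be the columns of $\sigma^{ij}(t_0,z)$ and $\sigma^{ij}(t_0,z')$. Then
\begin{equation}\label{key}
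C_1\psi_c\le\sup_{i,j}\Big\{\sum_lD^2_{y,s,\xi}\psi\Big[e_l',\ q\cdot e_l',\ \frac{e_l-e_l'}{\eps}\Big]
+\frac{f^{ij}(t_0,z)-\mu f^{ij}(t_0,z')}{\eps R}\Big\}.
\end{equation}
\end{lemma}

\subsection{Maximum principle}

We write $\partial_T\cO=(\{0\}\times\overline\cO)\cup([0,T]\times\partial\cO)$.

\begin{theorem}\label{max}
Assume {\bf(H)}, and let $S,S'$ satisfy {\bf(O)}. Let $u$ be a subsolution in $\cO$ for $(\bB,S)$, and let $v$ be a supersolution in $\cO$ for $(\bB',S')$. Suppose that $|u|,|v|,\Lip S\le L$. Suppose also that one of the two functions has its sub- or supersolution property on the whole torus and is $L$-Lipschitz in $x$. Then
\[
\sup_{[0,T]\times\overline\cO}(u-v)^+\le C\Big(\sup_{\partial_T\cO}(u-v)^++\|(S-S')^+\|_\infty+\varrho(\bB,\bB')\Big),
\]
where $C$ depends on $u,v,S,S'$ only through $L$, and not on $\cO$.
\end{theorem}

\begin{proof}
\emph{Step 1: choice of the constants.} Put $c_0=L^2/2+2$ and $\bar\xi=2L+2$. We use Lemma \ref{test}(a) with $\eta=1/2$ and $\ell=2c_0+2+\bar\xi$. On its domain, $z$ and $z'$ stay in a fixed bounded set, and \eqref{rel} gives $|z-z'|+|\mu-1|\le C\eps$. By {\bf(H)}, the right side of \eqref{key} is then at most a constant $C_0$ independent of $\eps$. We take $C_1=2C_0+1$ and reduce $\tau$ so that $C_1\tau\le1$. Since $\psi_c\ge1/2$, inequality \eqref{key} cannot hold.

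Let $|I|\le\tau$, and define
\[
M=\sup_{I\times\overline\cO}(u-v)^+,\qquad
E=\sup_{(\{t_1\}\times\overline\cO)\cup(I\times\partial\cO)}(u-v)^++\|(S-S')^+\|_\infty .
\]
We claim that
\begin{equation}\label{onestep}
\eps:=\frac{M}{c_0+2}\le\max\{E,\ \varrho(\bB,\bB')/\delta\}.
\end{equation}
Applying this on $\lceil T/\tau\rceil$ consecutive intervals proves the theorem. Suppose that \eqref{onestep} fails. Since $\eps\le L\le\ell$, Lemma \ref{test}(a) applies with this value of $\eps$.

\emph{Step 2: lowering the test function.} We consider the points $(t,x,y)$ with $t\in I$ and $|\xi|\le\bar\xi$. If $v$ is the Lipschitz function we require $x\in\overline\cO$, and otherwise we require $y\in\overline\cO$. This set is compact modulo periods. On it,
\begin{equation}\label{lower}
\psi\ge c+\tfrac12|\xi|^2-\tfrac12\ge L|\xi|+c-c_0+\tfrac32,
\end{equation}
while $u(t,x)-v(t,y)\le\eps(c_0+2+L|\xi|)$. So \eqref{ineq} holds on the whole set when $c_*=2c_0+1$.

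Let $c_*$ be the least number in $[c_0,2c_0+1]$ with this property, and suppose that $c_*>c_0$. By semicontinuity, and because $\Psi_s>0$, equality holds at some point. We check that Lemma \ref{touch} applies there.

Suppose that $t=t_1$, or that the constrained variable lies on $\partial\cO$, or that $u(t,x)\le S(t,x)$. In each case
\[
u(t,x)-v(t,y)\le E+L|x-y|<\eps(1+L|\xi|),
\]
where in the third case we use $v\ge S'$ and $\Lip S\le L$. By \eqref{lower}, the inequality \eqref{ineq} is then strict.

Next, \eqref{ineq} at $\xi=0$ gives $u-v\le\eps(c(t)+\frac12)$ on $\overline\cO$. Hence for $|\xi|=\bar\xi$,
\[
u(t,x)-v(t,y)\le\eps\big(c(t)+\tfrac12+L\bar\xi\big)<\eps\big(c(t)-\tfrac12+\tfrac12\bar\xi^{\,2}\big)\le\eps\psi ,
\]
and \eqref{ineq} is again strict.

The point of equality therefore satisfies the hypotheses of Lemma \ref{touch}, which is impossible by Step 1. Thus $c_*=c_0$. Taking $\xi=0$ in \eqref{ineq} now gives $M\le\eps(c_0+\frac32)<M$. This contradiction proves \eqref{onestep}.
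\end{proof}

\section{Estimates for the uniform norm and the gradient, and existence}

Assumption {\bf(HG)} is in force in this section, except in Remark \ref{local}.

\subsection{A priori estimates}

\begin{proposition}\label{sup}
There is $\tau>0$ such that every solution satisfies, on each interval $I=[t_1,t_2]$ of length at most $\tau$,
\[
\inf u(t_1)-3\le u\le\max\{\sup u(t_1),\sup S\}+3 .
\]
\end{proposition}

\begin{proof}
For a constant $a$, put $w^a_t=\sP_{t_1,t}\,a$. By Remark \ref{scale}, if $\tau$ is small, then for every $a$ this function is defined on $\T^d$, satisfies $\|w^a_t-a\|_{C^2}\le1$, and has $\lambda\ge1/2$ along its characteristics. Let $C_0$ bound $|F|$ on $\{|p|,|X|\le1\}$, put $C_1=2C_0+1$, and assume $C_1\tau\le1$.

Let $a_0=\max\{\sup u(t_1),\sup S\}+1$, and let $a_*$ be the least $a\ge a_0$ such that $u\le w_t^{a+C_1(t-t_1)}$ on $I\times\T^d$. If $a_*>a_0$, equality holds at a point where $t>t_1$ and $u>S$. Then \eqref{base} gives $C_1/2\le C_0$, which is false. Hence $u\le a_0+2$. The lower bound is proved in the same way.
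\end{proof}

The next estimate is what makes the theory global. Its proof uses the concave term $-\kappa s^2$, a classical device of Bernstein's method (see \cite{Bar}).

\begin{proposition}\label{grad}
For every $M$ there is $\tau>0$ with the following property. Let $S$ satisfy {\bf(O)}, let $|I|\le\tau$, and let $u$ be a solution such that $|u|\le M$ on $I$ and $R:=\sup_{t\in I}\Lip u(t)<\infty$. Then
\[
R\le2\max\{1,\ \Lip u(t_1),\ \Lip S\}.
\]
\end{proposition}

\begin{proof}
Suppose the contrary. We use Lemma \ref{test}(b) with this $R$, with $\ell=M+1$ and with $\eta=\kappa=1/(200\ell^2)$. Then
\begin{equation}\label{psib}
\big|\psi-c-\tfrac12|\xi|^2\big|\le0.01,\qquad\psi_{ss}\le-\kappa,\qquad\psi_c\ge\tfrac12 .
\end{equation}
We take $\eps\le\eps_0(R)$ with $\eps R\le1$. The constants below do not depend on $R$ or $\eps$.

\emph{Step 1: the right side of \eqref{key} is bounded.} Both $|p|$ and $|q|$ are comparable to $R$. The map $n$ satisfies $|Dn(p)|+|Dn(p)\,p|\le C/|p|$. By \eqref{rel},
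\[
|n(p)-n(q)|\le|n(p)-n(\mu q)|+|n(\mu q)-n(q)|\le\frac CR\big(|p-\mu q|+|\mu-1|\big)\le C\eps .
\]
So $|e_l-e_l'|\le C\eps$, and $q\cdot e_l'$ is the only large entry in the first term of \eqref{key}. By \eqref{psib},
\[
D^2\psi\Big[e_l',\,q\cdot e_l',\,\frac{e_l-e_l'}\eps\Big]\le-\kappa|q\cdot e_l'|^2+C|q\cdot e_l'|+C\le C .
\]
With primes denoting values at $z'$, we also have
\[
f-\mu f'=(b-b')\cdot p+b'\cdot(p-\mu q)+(\bar f-\bar f')+(1-\mu)\bar f'\le C\eps R .
\]
Thus the right side of \eqref{key} is at most a constant $C_0$. We take $C_1=2C_0+1$, so that \eqref{key} cannot hold, and reduce $\tau$ so that $C_1\tau\le0.02$.

\emph{Step 2: lowering the test function.} We consider \eqref{ineq} with $v=u$, for $t\in I$ and $\frac12\le|\xi|\le\frac32$. By the definition of $R$ we have $u(t,x)-u(t,y)\le\eps R|\xi|$, and by \eqref{psib}
\begin{equation}\label{annulus}
\psi-|\xi|\ge c-0.51+\tfrac12(|\xi|-1)^2 .
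\end{equation}
So \eqref{ineq} holds everywhere when $c_*=0.6$. Let $c_*$ be the least number in $[0.4,0.6]$ for which it does.

By \eqref{annulus}, the inequality is strict when $|\xi|=\frac12$ or $|\xi|=\frac32$. If $t=t_1$ or $u(t,x)=S(t,x)$, our assumption on $R$ gives $u(t,x)-u(t,y)\le\eps R|\xi|/2$. The inequality is strict there too, because $\psi-|\xi|/2\ge0.39-\frac18>0$. At any other point, equality is excluded by Lemma \ref{touch} and Step 1. Hence $c_*=0.4$.

Taking $|\xi|=1$, we find
\[
u(t,x)-u(t,y)\le0.93\,R\,|x-y|\qquad\text{for } t\in I,\ |x-y|=\eps .
\]
This holds for all small $\eps$, so $R\le0.93R$, which is absurd.
\end{proof}

\subsection{Existence, uniqueness and dependence on the noise}

\begin{theorem}\label{exist}
Assume {\bf(HG)} and {\bf(O)}, and let $u_0\ge S(0)$ be Lipschitz. For every rough path $\bB$, the problem \eqref{eq} has exactly one solution $u$ with $u(0)=u_0$. It is Lipschitz in $x$, uniformly in $t$. For smooth $B$ it is the viscosity solution of \eqref{classical}. Two such solutions satisfy
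\begin{equation}\label{lipdep}
\|u-u'\|_\infty\le C\big(\|u_0-u_0'\|_\infty+\|S-S'\|_\infty+\varrho(\bB,\bB')\big),
\end{equation}
where $C$ depends on the data only through their uniform norms and Lipschitz constants. The same statements hold for the equation without obstacle.
\end{theorem}

\begin{proof}
\emph{Step 1: smooth paths.} Under {\bf(HG)}, the matrices $\sigma^{ij}$ are independent of $r$ and Lipschitz in $x$, uniformly in $p$. The terms $f^{ij}+\sum_kH_k\dot B^k$ are Lipschitz in $r$, and Lipschitz in $x$ with constant $C(1+|p|)$. These are the standard conditions for comparison and Perron's method \cite[Sections 3, 4 and 8]{CIL}. So \eqref{classical} has a unique continuous viscosity solution.

The usual doubling of variables also gives
\[
u(t,x)-u(t,y)\le C'e^{C't}\big(\eps+|x-y|^2/\eps\big)\qquad\text{for all }\eps>0,
\]
with $C'$ depending on $\|\dot B\|_\infty$. Hence $u$ is Lipschitz in $x$. By Lemma \ref{stab} it is a solution in our sense.

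\emph{Step 2: passage to the limit.} Let $B^n$ be smooth paths converging to $\bB$, with solutions $u^n$. Iterating Proposition \ref{sup}, we bound $u^n$ uniformly in $n$. Iterating Proposition \ref{grad}, we then bound $\Lip u^n$ uniformly in $n$. Theorem \ref{max} now gives $\|u^n-u^{n'}\|_\infty\le C\varrho(B^n,B^{n'})$. So $u^n$ converges uniformly to a function $u$ which is Lipschitz in $x$, and $u$ is a solution by Lemma \ref{stab}.

Theorem \ref{max} needs only one of the two functions to be Lipschitz. It therefore gives uniqueness among all solutions, and also \eqref{lipdep}.

For the equation without obstacle, take for $S$ a constant which is smaller than the lower bound given by Proposition \ref{sup}. That bound does not involve $S$.
\end{proof}

\begin{remark}
Let $B$ be a Brownian motion with its Stratonovich lift, and let $\alpha\in(\frac13,\frac12)$. Off a single null set, the theorem solves \eqref{eq} for all data at once. If $u_0$ and $S$ are random and adapted, so is $u$, by \eqref{lipdep} applied on $[0,t]$. Mollifications of $B$ converge in probability for $\varrho$ \cite{FV}. Hence \eqref{lipdep} also gives the Wong--Zakai theorem for \eqref{eq} in the uniform norm.
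\end{remark}

\begin{remark}\label{local}
If only the second part of {\bf(HG)} holds, a solution still exists for a short time. Let $L\ge1$ bound the uniform norms and Lipschitz constants of $u_0$ and $S$. Cut the $H_k$ off outside a neighbourhood of $\{|r|\le L+3,\ |p|\le2L\}$. By Propositions \ref{sup} and \ref{grad}, the solution of the modified problem solves \eqref{eq} on a first interval. It is unique by Theorem \ref{max}, and can be continued as long as $\|u(t)\|_\infty+\Lip u(t)$ stays bounded.
\end{remark}

\subsection{The comparison theorem for semicontinuous solutions}

When the noise does not depend on $u$, all the Lipschitz assumptions on the data can be dropped.

\begin{theorem}\label{semi}
Assume {\bf(HG)} with $H_k=H_k(x,p)$, and let $S$ be continuous. If $u$ is a bounded subsolution, $v$ is a bounded supersolution and $u(0)\le v(0)$, then $u\le v$. For every continuous $u_0\ge S(0)$ there is exactly one solution, and it depends continuously on $(u_0,S,\bB)$.
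\end{theorem}

\begin{proof}
Let $C$ be the Lipschitz constant of $F$ in $r$. For smooth $B$ and $E\ge0$, adding $Ee^{Ct}$ to a supersolution of \eqref{classical} gives a supersolution for the obstacle $S+E$. Therefore two solutions $w,w'$ with Lipschitz data and the same path satisfy
\begin{equation}\label{contr}
\|w-w'\|_\infty\le e^{CT}\max\{\|w(0)-w'(0)\|_\infty,\ \|S-S'\|_\infty\}.
\end{equation}
By \eqref{lipdep} this extends to rough paths. Together with Lemma \ref{stab}, it yields solutions for continuous data, depending continuously on $(u_0,S,\bB)$.

Now let $u,v$ be as in the statement. The function $u(0)\vee S(0)$ is upper semicontinuous and lies below the lower semicontinuous function $v(0)$. So there is a continuous $u_0$ between them. Sup- and inf-convolution in $x$ give Lipschitz data $u_0^-\le u_0\le u_0^+$ and $S^-\le S\le S^+$, with $u_0^\pm\ge S^\pm(0)$, as close to $u_0$ and $S$ as we wish. Let $w^\pm$ be the corresponding solutions.

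The function $u$ is a subsolution for $S^+$, and $v$ is a supersolution for $S^-$. Theorem \ref{max} gives $u\le w^+$ and $w^-\le v$. By \eqref{contr}, $w^+-w^-$ is arbitrarily small.
\end{proof}

\section{Motion by mean curvature with inhomogeneous noise}

The level set equation
\begin{equation}\label{mcf}
du=\tr\Big[\Big(I-\frac{Du\otimes Du}{|Du|^2}\Big)D^2u\Big]dt+\sum_kH_k(x,Du)\circ dB^k
\end{equation}
is singular at $Du=0$, so it needs a separate argument. We assume that each $H_k$ is periodic in $x$, positively homogeneous of degree one in $p$, and smooth for $p\ne0$. The choice $H_k=\beta_k(x)|p|$ adds the noise $\sum_k\beta_k(x)\circ\dot B^k$ to the normal velocity. The $\beta_k$ may change sign.

For smooth $B$ and continuous $u_0$, equation \eqref{mcf} has a unique continuous viscosity solution. The solution map preserves order and commutes with $u\mapsto g(u)$ for every continuous nondecreasing $g$ \cite{Gig}.

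\begin{theorem}\label{front}
The map $(u_0,B)\mapsto u$ has a unique continuous extension to $u_0\in C(\T^d)$ and all rough paths, with values in $C([0,T]\times\T^d)$. If $u$ and $v$ correspond to $(u_0,\bB)$ and $(v_0,\bB')$, and
\[
\omega_t(\eps)=\sup_{|x-y|\le\eps}\big(u(t,x)-v(t,y)\big),
\]
then
\begin{equation}\label{avoid}
\omega_t(\eps)\le\omega_0\big(C\eps+C\varrho(\bB,\bB')\big)\qquad\text{for all }\eps\ge0,\ t\le T .
\end{equation}
The extension preserves order and commutes with continuous nondecreasing functions.
\end{theorem}

As in the deterministic theory, the last two properties imply that the set $\{u(t)\ge0\}$ depends only on $\{u_0\ge0\}$ and $\bB$. Inequality \eqref{avoid} is a quantitative avoidance principle for these sets.

\begin{proof}
It suffices to prove \eqref{avoid} for smooth paths. The case $\eps=0$ then gives the extension, and all the properties pass to the limit.

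\emph{Step 1: the test function.} By homogeneity the characteristics define a flow on $\T^d\times\mathbb S^{d-1}$. Let $X_t$ and $X'_t$ be its first components for the two paths, started at time $t_1$. For $\frac12\le|\xi|\le6$ and $\hat\xi=\xi/|\xi|$, consider the map
\[
(y,\xi)\longmapsto\Big(X'_t(y,\hat\xi),\ \frac{X_t(y+\eps\xi,\hat\xi)-X'_t(y,\hat\xi)}{\eps}\Big).
\]
Suppose that $t-t_1\le\tau$ and $\varrho(\bB,\bB')/\delta\le\eps\le1$. As in Lemma \ref{test}(a), this map is within $C(\tau^\alpha+\delta)$ of the identity in $C^2$. Let $\psi_t$ be the function $|\xi|$ composed with its inverse. For $\tau$ and $\delta$ small, $\|\psi_t-|\xi|\|_{C^2}\le\frac1{10}$ on $\{1\le|\xi|\le5\}$.

The function $\rho(t,x,y)=\psi_t(y,(x-y)/\eps)$ is the solution, given by the method of characteristics, of
\begin{equation}\label{rho}
\partial_t\rho=\sum_kH_k(x,\rho_x)\dot B^k-\sum_kH_k(y,-\rho_y)\dot B'^k,\qquad\rho(t_1)=|x-y|/\eps .
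\end{equation}
Indeed, by Euler's identity that solution is constant along characteristics.

\emph{Step 2: doubling.} Let $g$ be smooth, with $g=0$ on $(-\infty,3]$, $g'>0$ on $(3,\infty)$, and $g(4)>2\|u\|_\infty+2\|v\|_\infty$. Let $\gamma>0$, and assume $C_1\tau\le\frac12$, where $C_1$ is chosen below. We maximize
\[
u(t,x)-v(t,y)-g\big(\rho+C_1(t-t_1)\big)-\gamma(t-t_1)
\]
over $t\in I$ and $|\xi|\le5$. The term in $g$ vanishes for $1\le|\xi|\le2$, and we extend it by zero to $|\xi|\le1$. The maximum is not attained at $|\xi|=5$. Suppose that it is attained at a time $t>t_1$, and apply the theorem of sums \cite[Theorem 8.3]{CIL}.

If $g'=0$ at that point, the first and second derivatives of the term in $g$ vanish, and we get $\gamma\le0$, which is false.

If $g'>0$, the gradients $p=g'\rho_x$ and $q=-g'\rho_y$ are nonzero, and their directions differ by at most $C\eps$. Let $e_l$ and $e'_l$ be the columns of the orthogonal projections onto $p^\perp$ and $q^\perp$, so that $|e_l-e'_l|\le C\eps$. The noise terms cancel, by \eqref{rho} and homogeneity. The matrix $g''D\rho\otimes D\rho$ vanishes on $(e_l,e'_l)$. We are left with
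\[
\gamma+C_1g'\le g'\sum_lD^2\psi\Big[e_l',\frac{e_l-e_l'}{\eps}\Big]\le C_0\,g' ,
\]
where $C_0$ depends only on $d$. This is false for $C_1=C_0$.

So the maximum is attained at $t_1$. Letting $\gamma\to0$ gives $\omega_t(2\eps)\le\omega_{t_1}(5\eps)$. For $\eps>1$ we simply have $\omega_t(\eps)\le\max u(t_1)-\min v(t_1)=\omega_{t_1}(\sqrt d\,\eps)$. Iterating over consecutive intervals proves \eqref{avoid}.
\end{proof}

\section{Appendix}

We prove Lemma \ref{touch}. As in \cite{LS3}, we use transported paraboloids to reduce the problem to the theorem of sums \cite[Theorem 8.3]{CIL}, which we need in the following form.

\medskip
\emph{Let $w_1$ be upper and $w_2$ lower semicontinuous. Suppose that
\[
w_1(t,\zeta)-w_2(t,\zeta')-\beta_0t-\tfrac12A'[\zeta,\zeta']
\]
has a local maximum at $(t_0,0,0)$. Suppose that, near $(t_0,0)$, the time components of the parabolic superjets of $w_1$ are bounded above, and those of the subjets of $w_2$ are bounded below. Then for every $\gamma>0$ there are $(\beta_1,0,X_1)\in\overline{\mathcal P}^{2,+}w_1(t_0,0)$ and $(\beta_2,0,X_2)\in\overline{\mathcal P}^{2,-}w_2(t_0,0)$ such that
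\[
\beta_1-\beta_2=\beta_0,\qquad -N_0I\le\diag(X_1,-X_2)\le A'+\gamma I,
\]
where $N_0$ depends only on $A'$ and $\gamma$.}

\begin{proof}[Proof of Lemma \ref{touch}]
We translate $x$ and $y$ separately, so that $x_0=y_0=0$. The letters $r,s,p,q,\mu,\Psi_c$ denote the values at the point of equality. Let $A$ be the Hessian at the origin of $(x,y)\mapsto\Psi_{t_0}^{c(t_0)}(x,y,s+q\cdot y)$. By \eqref{Psi},
\begin{equation}\label{A}
A[e,e']=\eps R\,D^2\psi\Big[e',\,q\cdot e',\,\frac{e-e'}\eps\Big],\qquad\Psi_c=\eps R\,\psi_c .
\end{equation}
Fix $\gamma>0$, and let $N_0$ correspond to $A'=A+\gamma I$. For a large number $N>2N_0\max\{1,1/\mu\}$, define
\[
\varphi^{\zeta,a}(x)=r+p\cdot x+a+\tfrac N2|x-\zeta|^2,\qquad
\chi^{\zeta',a'}(y)=s+q\cdot y+a'-\tfrac N2|y-\zeta'|^2 .
\]
Put $\varphi_t^{\zeta,a}=\sP_{t_0,t}\varphi^{\zeta,a}$ and $\chi_t^{\zeta',a'}=\sP'_{t_0,t}\chi^{\zeta',a'}$, where $\sP'$ corresponds to $\bB'$. By \eqref{var}, these functions increase strictly with $a$ and $a'$. Below, $(t,c,\zeta,a,\zeta',a')$ stays near the base value $(t_0,c(t_0),0,0,0,0)$, with $t\le t_0$.

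\emph{Step 1: a quantity which the noise does not change.} Let
\[
G_t(x,y)=\Psi^c_t\big(x,y,\chi_t^{\zeta',a'}(y)\big)-\varphi_t^{\zeta,a}(x).
\]
At the base value, $G$ and its gradient vanish at the origin. Its Hessian there is $A-N\diag(I,\mu I)$, which is negative definite for large $N$. We fix a small closed ball $D$ centred at $0$. For parameters near the base value, $G_t$ is strictly concave on $D\times D$ and has a unique critical point, close to the origin.

At time $t_0$ we can write
\[
\max_{D\times D}G_{t_0}=\Gamma(c,\zeta,\zeta',a')-a ,
\]
with $\Gamma$ smooth. At the base value, differentiation gives
\begin{equation}\label{Gam}
\Gamma=0,\quad\Gamma_c=\Psi_c,\quad\Gamma_{a'}=\mu,\quad D_{\zeta,\zeta'}\Gamma=0,\quad
D^2_{\zeta,\zeta'}\Gamma=A+A\big(N\diag(I,\mu I)-A\big)^{-1}A .
\end{equation}
We take $N$ so large that the last matrix is at most $A+\gamma I/2$.

The function $G_t$ vanishes together with its gradient at $(x,y)$ exactly when
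\[
j\varphi_t^{\zeta,a}(x)=\cT^c_t\big(j\chi_t^{\zeta',a'}(y)\big).
\]
Since $\cT^c_t=\Phi_{t_0,t}\circ\cT^c_{t_0}\circ\Phi'_{t,t_0}$, the two flows carry such a pair of jets at time $t_0$ to such a pair at time $t$. By concavity, $a=\Gamma$ therefore implies $\max G_t=0$. As $G_t$ decreases strictly in $a$, we conclude that
\begin{equation}\label{inv}
\max_{D\times D}G_t\ge0\quad\Longrightarrow\quad a\le\Gamma(c,\zeta,\zeta',a').
\end{equation}

\emph{Step 2: the transformed functions.} Inequality \eqref{ineq} at time $t_0$, taken with $y=0$ and then with $x=0$, shows that $u(t_0)\le\varphi^{0,0}$ and $v(t_0)\ge\chi^{0,0}$ on $D$. In both cases equality holds only at the origin. For a small $\rho>0$ and for $(t,\zeta,\zeta')$ near $(t_0,0,0)$, we may thus define
\begin{align*}
\hat u(t,\zeta)&=\min\{a\in[-\rho,\rho]:\ \varphi_t^{\zeta,a}\ge u(t)\text{ on }D\},\\
\hat v(t,\zeta')&=\max\{a'\in[-\rho,\rho]:\ \chi_t^{\zeta',a'}\le v(t)\text{ on }D\}.
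\end{align*}
The function $\hat u$ is upper semicontinuous, $\hat v$ is lower semicontinuous, and both vanish at $(t_0,0)$.

If $\hat u>-\rho$, then $\varphi_t^{\zeta,\hat u}$ touches $u(t)$ in $D$. If $\hat v<\rho$, then $\chi_t^{\zeta',\hat v}$ touches $v(t)$ in $D$. We choose $D$, then $\rho$, and then the neighbourhood so small that these points of contact are interior to $D$, and that $u>S$ at the first one.

When both contacts occur, \eqref{ineq} says that $G_t\ge0$ at the pair of contact points. Then \eqref{inv} gives
\[
\hat u(t,\zeta)\le\Gamma\big(c(t),\zeta,\zeta',\hat v(t,\zeta')\big).
\]
Near $(t_0,0,0)$ this also holds when $\hat u=-\rho$ or $\hat v=\rho$, by semicontinuity and because $\Gamma_{a'}>0$.

By \eqref{Gam}, Taylor's formula and Young's inequality, we deduce that for $t\le t_0$
\begin{equation}\label{sums}
\hat u(t,\zeta)-g\big(\hat v(t,\zeta')\big)\le(C_1\Psi_c-\gamma)(t-t_0)+\tfrac12(A+\gamma I)[\zeta,\zeta'],
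\end{equation}
where $g(a')=\mu a'+Ca'^2$. The constant $C$ does not depend on $\rho$, so we may assume that $g'>0$ on $[-\rho,\rho]$. For $t>t_0$ we set $\hat u=-\rho$ and $\hat v=\rho$. This preserves semicontinuity, and \eqref{sums} then holds in a full neighbourhood.

\emph{Step 3: the inequality satisfied by $\hat u$.} Let $(\beta,\pi,X)$ be a superjet of $\hat u$ at a point $(\bar t,\bar\zeta)$ near $(t_0,0)$. If $\hat u(\bar t,\bar\zeta)=-\rho$, this point is a minimum and $\beta=0$. Otherwise $\bar t\le t_0$. Choose $\beta'<\beta$ and a matrix $W>X$ with $W\ge-NI/2$. The polynomial
\[
Q(t,\zeta)=\hat u(\bar t,\bar\zeta)+\beta'(t-\bar t)+\pi\cdot(\zeta-\bar\zeta)+\tfrac12W[\zeta-\bar\zeta]
\]
lies above $\hat u$ near $(\bar t,\bar\zeta)$ for $t\le\bar t$. For such $(t,\zeta)$ we therefore have
\begin{equation}\label{above}
\varphi_t^{\zeta,Q(t,\zeta)}\ge u(t)\quad\text{on }D .
\end{equation}
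The envelope $\phi(t,x)=\min_{\zeta\in\R^d}\varphi^{\zeta,Q(t,\zeta)}(x)$ is a quadratic polynomial, with
\[
\partial_t\phi=\beta',\qquad D^2\phi=NW(NI+W)^{-1}\le W,\qquad -NI\le D^2\phi\le NI .
\]

Let $\bar x$ be a point of contact for $(\bar t,\bar\zeta)$, and let $\bar x'$ be its foot. By \eqref{above}, the function $\zeta\mapsto\varphi_{\bar t}^{\zeta,Q(\bar t,\zeta)}(\bar x)$ has a local minimum at $\bar\zeta$. Formula \eqref{var} then gives
\begin{equation}\label{foot}
\pi=N(\bar x'-\bar\zeta).
\end{equation}
So $\bar\zeta$ is the minimizer in the definition of $\phi(\bar t,\bar x')$. In particular $\phi(\bar t,\cdot)$ belongs to a bounded set of quadratic polynomials which does not depend on the superjet. Hence $w(t)=\sP_{t_0,t}\phi(t)$ is defined on $D$ for $t$ near $\bar t$, once $\bar t$ lies in a fixed neighbourhood of $t_0$.

Let $(t,x)$ be near $(\bar t,\bar x)$ with $t\le\bar t$. Let $x'$ be the foot of $x$ for $\phi(t)$, and let $\zeta$ be the minimizer for $\phi(t,x')$, which is near $\bar\zeta$. The functions $\phi(t)$ and $\varphi^{\zeta,Q(t,\zeta)}$ have the same jet at $x'$. So their transports agree at $x$, and \eqref{above} gives $w(t,x)\ge u(t,x)$, with equality at $(\bar t,\bar x)$. By \eqref{base},
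\[
\lambda_{t_0,\bar t}\,\beta'\le F\big(\bar t,jw(\bar t,\bar x),D^2w(\bar t,\bar x)\big).
\]

This has two consequences. First, $\beta$ is bounded above, independently of the superjet. Second,
\begin{equation}\label{ju}
(\beta,0,X)\in\overline{\mathcal P}^{2,+}\hat u(t_0,0),\quad X>-NI/2\quad\Longrightarrow\quad\beta\le F(t_0,z,X).
\end{equation}
To see this, take an approximating sequence of superjets, and choose $\beta'\to\beta$ and $W\to X$ along it. By \eqref{foot}, $\bar x'\to0$. By \eqref{flow}, $\lambda_{t_0,\bar t}\to1$ and $w(\bar t)-\phi(\bar t)\to0$ in $C^2$. Then \eqref{ju} follows from $D^2\phi\le W$ and the ellipticity of $F$.

The symmetric argument shows that the time components of the subjets of $\hat v$ are bounded below, and that
\begin{equation}\label{jv}
(\tilde\beta,0,Y)\in\overline{\mathcal P}^{2,-}\hat v(t_0,0),\quad Y<NI/2\quad\Longrightarrow\quad\tilde\beta\ge F(t_0,z',Y).
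\end{equation}

\emph{Step 4: conclusion.} We apply the theorem of sums to \eqref{sums}, with $w_1=\hat u$ and $w_2=g(\hat v)$. Since $g'(0)=\mu$ and the gradient component is zero, the limiting subjet of $g(\hat v)$ has the form $(\mu\tilde\beta,0,\mu Y)$, where $(\tilde\beta,0,Y)$ is a limiting subjet of $\hat v$. We obtain
\[
\beta-\mu\tilde\beta=C_1\Psi_c-\gamma,\qquad-N_0I\le\diag(X,-\mu Y)\le A+2\gamma I .
\]
By the choice of $N$, both \eqref{ju} and \eqref{jv} apply. Therefore
\begin{align*}
C_1\Psi_c-\gamma&\le F(t_0,z,X)-\mu F(t_0,z',Y)\\
&\le\sup_{i,j}\Big\{\sum_l(A+2\gamma I)[e_l,e_l']+f^{ij}(t_0,z)-\mu f^{ij}(t_0,z')\Big\}.
\end{align*}
Letting $\gamma\to0$ and using \eqref{A} gives \eqref{key}.
\end{proof}

\end{document}
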